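\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\stage}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Unclouding the sky of hyperbolic manifolds by closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a lattice of isometries of the real hyperbolic $n$-space, with $n\geq 3$. We prove that any $\Ga$-invariant family of horoballs and tubes with disjoint interiors can be shrunk, by an amount independent of $\Ga$ and of the family, so as to miss the convex hull of the limit set of a nearly Fuchsian closed surface subgroup of $\Ga$. Hence every cusped hyperbolic $n$-manifold of finite volume contains a closed quasi-Fuchsian surface of universally bounded height. In dimension $3$, we give applications to thick parts and to Dehn fillings.
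\end{abstract}

\maketitle

\section{Introduction}

Let $\HH^n$ be the real hyperbolic $n$-space. A {\it tube} of radius $\rho$ is the closed $\rho$-neighbourhood of a proper totally geodesic subspace, possibly a point. We call {\it cloud} a horoball or a tube. Given a cloud $W$ and $t\geq0$, the {\it shrunk cloud} $W(t)$ is the set of points of $W$ at distance at least $t$ from $\partial W$.

Parkkonen and Paulin \cite{PP1,PP2} discovered that disjoint horoballs, once shrunk by a universal amount, always let some geodesic through. They deduced that a cusped negatively curved manifold of finite volume has a closed geodesic whose height in a given cusp is bounded independently of the manifold. The aim of this paper is to prove that in constant curvature, a whole closed surface gets through.

Let $S$ be a closed orientable surface of genus at least $2$, and let $0<\delta<1$. We say that a group of isometries of $\HH^n$ isomorphic to $\pi_1S$ is a {\it $\delta$-Fuchsian surface group} if there are a length metric on $S$ and an equivariant continuous map $F:\widetilde S\to\HH^n$ such that
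$$
(1-\delta)\,d(x,y)-\delta\;\leq\; d(F(x),F(y))\;\leq\;(1+\delta)\,d(x,y)+\delta
$$
for all $x,y$, and such that the image of every ball of radius $1/\delta$ is within Hausdorff distance $\delta$ of a totally geodesic disc. Such a group is convex cocompact, that is, quasi-Fuchsian.

\begin{theo}\label{theo:main}
For all $n\geq3$ and $0<\delta<1$, there exists $t=t(n,\delta)$ with the following property. Let $\Ga$ be a lattice of isometries of $\HH^n$, and let $\mathcal W$ be a $\Ga$-invariant set of clouds with pairwise disjoint interiors. Then $\Ga$ contains a $\delta$-Fuchsian surface group, the convex hull of whose limit set avoids $W(t)$ for every $W$ in $\mathcal W$.
\end{theo}

The content of the theorem is that $t$ depends neither on $\Ga$ nor on $\mathcal W$. It fails for $n=2$, since nonuniform lattices are then virtually free. We make no attempt to optimise $t$. Our proof uses the homogeneity of $\HH^n$, and does not cover variable curvature.

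\medskip
Let $V$ be a finite volume hyperbolic manifold with a cusp $e$. As in \cite{PP1}, the {\it height} of a compact subset of $V$ is the maximum on it of the Busemann function of $e$, normalised to vanish on the boundary of the maximal Margulis neighbourhood of $e$. The convex core of a quasi-Fuchsian subgroup of $\pi_1V$ maps to a compact subset of $V$, which contains all the closed geodesics of the subgroup.

\begin{coro}\label{coro:height}
If $V$ has dimension $n\geq3$, then $\pi_1V$ contains a $\delta$-Fuchsian surface group whose convex core has height at most $t(n,\delta)$ in $V$.
\end{coro}

\begin{coro}\label{coro:three}
There are universal constants $\eps_0>0$ and $N_0$ such that, for every orientable hyperbolic $3$-manifold $V$ of finite volume, $\pi_1V$ has a closed quasi-Fuchsian surface subgroup $\Sigma$ with the following properties:
\begin{enumerate}
\item the convex core of $\Sigma$ maps into the $\eps_0$-thick part of $V$;
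\item once at most $N_0$ slopes are excluded on each cusp, $\Sigma$ injects in the fundamental group of every Dehn filling of $V$.
\end{enumerate}
\end{coro}

These results belong to the search for surface subgroups in lattices. For closed hyperbolic $3$-manifolds, their existence is the theorem of Kahn and Markovi\'c \cite{KM1}; see \cite{Ham,KLM,KR} for other cocompact lattices. For cusped $3$-manifolds, Cooper, Long and Reid \cite{CLR} found closed essential surfaces. Quasi-Fuchsian ones were constructed by Masters and Zhang \cite{MZ}, Baker and Cooper \cite{BC} and Cooper and Futer \cite{CF}, and nearly Fuchsian ones by Kahn and Wright \cite{KW}, whose work is the closest to ours. In \cite{KW}, the height bound grows logarithmically with a cuff length that has to be large in terms of the manifold. To our knowledge, no bound independent of the manifold was known, even for $n=3$ and without control on $\delta$. Surfaces surviving Dehn fillings outside finite sets of slopes were obtained by Cooper and Long \cite{CL} and Li \cite{Li}.

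\medskip
The paper is arranged as follows. Section \ref{sec:geom} introduces the right-angled polygons, or tiles, from which the surfaces are built. Most are hexagons. The others are large polygons passing under a cloud, which we call umbrellas. The name, and the idea of steering a surface out of a cusp at a cost smaller than the rarity of the excursion, come from \cite{KW}.

In Section \ref{sec:gluing}, we prove an abstract gluing theorem: finitely many closed geodesics bound a surface as soon as they are followed by strings of tiles with exactly balanced local statistics. Assembling surfaces from solutions of linear matching equations is the method of \cite{Cal,KM1}. The statement is akin to the fatgraph constructions of Calegari and Walker \cite{CW}, and to Bowen's use of invariant measures to perturb free groups into lattices \cite{Bow}.

In Section \ref{sec:corr}, we show how to turn approximate balance into exact balance. This plays the role of the good pants homology of \cite{KM2}, but the correction is local. No mixing of any flow is used, and this is why our constants do not depend on $\Ga$.

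Theorem \ref{theo:main} is proved in Section \ref{sec:proof}. The decisive count is that excursions to depth $H$ in a cloud have frequency about $e^{-(n-1)H}$, whereas the umbrella needed for one of them has about $e^H$ sides. The corollaries are deduced in Section \ref{sec:appli}.

\section{The geometry of tiles, clouds and umbrellas}\label{sec:geom}

We fix $n\geq3$. The constants implied by $O(\cdot)$ depend only on $n$.

Let $G$ be the group of orientation preserving isometries of $\HH^n$. We identify it with the space of positive orthonormal frames, by means of a base frame $(e_1,\dots,e_n)$. Let $\HH^2$ be the plane tangent to $e_1,e_2$. Its orientation preserving isometries are extended to $\HH^n$ by acting trivially on the normal directions. We endow $G$ with a left invariant Riemannian distance $d$ which is invariant under conjugation by ${\rm O}(n)$, and denote by $B_\sigma$ the ball of radius $\sigma$ around the identity. Densities on $G$ and its powers refer to the Haar measure $dx$, which is bi-invariant. Let $a\in\SO(n)$ change the signs of $e_1,e_2$, and let $q\in \SO(n)$ change those of $e_2,e_3$.

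\medskip
Let $\lambda$ be the side length of the regular right-angled hexagon, so that $\cosh\lambda=2$, and let $\kappa\leq\lambda$ be the constant of Lemma \ref{lem:umbrella} below. A {\it tile} is a compact convex right-angled polygon in a totally geodesic plane, whose sides are alternately called {\it seams} and {\it rims}. We require that seams have length $\lambda$, and that nonadjacent sides are at distance at least $\kappa$. A tile comes with a parallel orthonormal frame of the normal bundle of its plane, which orients it. It may also carry a label.

Following the oriented boundary, each rim runs from its {\it entry seam} to its {\it exit seam}. The {\it frame} of a seam is the element of $G$ based at its midpoint, whose first vector points out of the tile, and whose last $n-2$ vectors form the given normal frame. {\it Turning a tile over} replaces each such frame $x$ by $xq$, and exchanges entry and exit seams.

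A {\it gluing} is an ordered pair of seams of tiles. If their frames are $x$ and $x'$, its {\it error} is $d(xa,x')$. The gluing is {\it exact} if the error is zero, in which case the two tiles are coplanar and adjacent. A {\it border} is a finite or bi-infinite sequence of rims of tiles, in which the exit seam of each rim is regarded as glued to the entry seam of the next.

\begin{lemm}\label{lem:axis}
Let $f$ be a bi-infinite border whose errors are at most $\eta$, with $\eta$ small. There are a geodesic line $A$, called the axis of $f$, and a unit normal vector field $\nu$ along $A$, with the following properties.
\begin{enumerate}
\item The rims of $f$, with their inward normal vectors, follow $(A,\nu)$ at distance $O(\eta)$.
\item We have $|\nabla\nu|=O(\eta)$, and $\int_A|\nabla\nu|=O(N\eta)$ if only $N$ gluings are inexact.
\item A rim separated by $k$ rims from all inexact gluings is within $O(\eta e^{-\kappa k})$ of $A$.
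\end{enumerate}
If an isometry shifts $f$, we may take $(A,\nu)$ invariant under it.
\end{lemm}

\begin{proof}
The rims form a broken line whose segments have length at least $\kappa$, and whose jumps in position and direction are $O(\eta)$. By the stability of broken geodesics, it stays within $O(\eta)$ of a line $A$. Between two consecutive inexact gluings, the rims lie on a single geodesic, along which the inward normal is parallel. The distance from this segment to $A$ decays exponentially away from its ends. We obtain $\nu$ by projecting the inward normals to $A$, and interpolating across the inexact gluings.
\end{proof}

A {\it hexagon} is a regular hexagonal tile whose seams are numbered $0,1,2$ along the boundary. Their frames are $x,xr,xr^2$, for a fixed rotation $r$ of $\HH^2$ of order $3$. Seam $0$ is called {\it free}, and the other two {\it rigid}.

The {\it step} with frame $x$ is the following border with three rims. It enters a hexagon through its free seam, of frame $x$. Seam $1$ of this hexagon is glued exactly to seam $1$ of a second hexagon, whose seam $2$ is glued exactly to seam $2$ of a third one. The step ends at the free seam of the third hexagon, whose frame is $xb$ with $b=rarar$. We identify steps with their frames, and put $c=ba$. Then consecutive steps $x,x'$ are glued with error $d(xc,x')$. The element $c$ is the translation of length $3\lambda$ along the line $A_0$ containing the step with frame $1$.

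For a line $A$, let $R_A$ be the isometry fixing $A$ pointwise and acting by $-1$ on its normal bundle. Let $\zeta$ be the identity if $n$ is odd, and the reflection in a hyperplane containing $\HH^2$ if $n$ is even. Then $\zeta$ commutes with $a$ and $r$, and the hexagons of the step $R_Ax\zeta\in G$ are the images under $R_A$ of those of the step $x$. We put $m=R_{A_0}\zeta$, which commutes with $c$. The steps $x$ and $xm$ run along the same segment, with their hexagons on opposite sides.

\medskip
We now turn to clouds. Given a large number $D$, let $\height_W+2D$ be the signed distance to $\partial W$, counted positively inside $W$. The function $\height_W$ is concave and $1$-Lipschitz. The height of a frame is that of its base point. Let $\beta_p$ be the Busemann function having the same value and gradient as $\height_W$ at $p$. We only consider clouds such that
\begin{equation}\label{eq:large}
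|\height_W-\beta_p|\leq 1\ \text{ on } B(p,D)\qquad\text{whenever } |\height_W(p)|\leq D.
\end{equation}
This holds for horoballs, and for tubes of radius at least some $\rho_0(D)\geq 5D$. The {\it low zone} of $W$ is
$$Z_W=\{-D\leq \height_W\leq h_0\},$$
where $h_0$ is a sufficiently large constant depending only on $n$.

The stabiliser $P_W$ of $W$ in $G$ is unimodular, and acts transitively on the hypersurface $\{\height_W=0\}$. Consider a $P_W$-invariant measure on a space of objects, each of which is equivariantly attached to a point of this hypersurface. For frames, we use the projection along the gradient lines of $\height_W$. The image of the measure is a constant multiple of the Riemannian measure of the hypersurface, and we call this constant its {\it mass}. By unimodularity, the mass does not depend on the rule of attachment.

For $|h|\leq D$, the restriction of $dx$ to $\{|\height_W-h|\leq1\}$ has mass comparable to $e^{-(n-1)h}$. A measure of mass $M$ on the frames based in $Z_W$ gives measure $O(M)$ to every unit ball of $G$.

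\begin{lemm}\label{lem:chain}
Let $\mu,\mu'$ be $P_W$-invariant measures of the same finite mass on the frames based in $Z_W$, and let $0<\sigma<1$. There is a $P_W$-invariant measure on the chains $(p_0,\dots,p_k)$ of frames based in $Z_W$, with $k=O(D/\sigma)$ and $d(p_i,p_{i+1})\leq\sigma$, under which $p_0$ and $p_k$ are distributed according to $\mu$ and $\mu'$.
\end{lemm}

\begin{proof}
Disintegrate $\mu$ and $\mu'$ over $\{\height_W=0\}$, and couple them independently over each point. Two coupled frames are based on the same gradient line. Join them by parallel transport along this line, followed by a path in $\SO(n)$.
\end{proof}

We end this section with the construction of umbrellas.

\begin{lemm}\label{lem:umbrella}
There are constants $H_0,\kappa>0$ such that the following holds. Let $\beta=\log x_n$ in the upper halfspace model, and let $\Pi$ be a totally geodesic plane on which $\beta$ has a finite maximum $H'$. Suppose given, together with one of its two sides in $\Pi$, either
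\begin{enumerate}
\item[(a)] a segment $s\subset\Pi$ of length $\lambda$ on which $\beta\geq H_0$, or
\item[(b)] a line $A\subset\Pi$ with $\max_A\beta\geq H_0$.
\end{enumerate}
Then $\Pi$ contains a tile on that side, with $O(e^{H'})$ sides, which has $s$ as a seam in Case (a), and has a rim on $A$ through the highest point of $A$ in Case (b). Call long this rim, or the two rims adjacent to $s$. All sides other than $s$ and the long rims are low, in the sense that they have length $O(1)$ and that $|\beta|=O(1)$ on them. The polygon is canonically determined by the data.
\end{lemm}

\begin{proof}
In Case (a), let $A,A'$ be the lines of $\Pi$ perpendicular to $s$ at its ends, and let $\alpha,\alpha'$ be their endpoints on the given side. In Case (b), let $A'=A$, with endpoints $\alpha,\alpha'$. The boundary of $\Pi$ is a Euclidean circle of radius $e^{H'}$. Let $I$ be its arc between $\alpha$ and $\alpha'$ on the given side. If $H_0$ is large, then so are $|\alpha-\alpha'|$ and the Euclidean diameters of $A$ and $A'$.

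Recall that if $z_1,z_2,z_3,z_4$ are in this order on the circle, then the distance $\ell$ between the lines $]z_1,z_2[$ and $]z_3,z_4[$ satisfies
$$\sinh^2\frac\ell2=\frac{|z_2-z_3|\,|z_4-z_1|}{|z_1-z_2|\,|z_3-z_4|}\;.$$
For $\varrho\in[1,2]$, consider the lines whose endpoints lie in $I$ and are at Euclidean distance $\varrho$. Let $A_-$ be the first one, starting from $\alpha$, at distance $\lambda$ from $A$. Define $A_+$ similarly from $\alpha'$ and $A'$. By the formula, they are separated from $\alpha$ and $\alpha'$ by gaps close to $\varrho/2$. Moreover, two of our lines are at distance $\lambda$ when they differ by a rotation of the circle through a certain arc, of length close to $\varrho\sqrt{3/2}$.

The real number of such rotations needed to pass from $A_-$ to $A_+$ is a continuous function of $\varrho$, whose ratio to $|I|/(\varrho\sqrt{3/2})$ is close to $1$. It therefore takes an integer value, and we choose the smallest $\varrho$ for which it does. We get a sequence $A,A_-,\dots,A_+,A'$ of $O(e^{H'})$ disjoint lines bounding a common region, with consecutive ones at distance $\lambda$. These lines and their successive common perpendiculars, with $s$ in Case (a), bound the polygon. The estimates on gaps and diameters show that the sides other than $s$ and the long rims are low.

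Finally, in a convex right-angled polygon, the lines containing nonadjacent sides are disjoint. If two such lines are very close, then the perpendiculars to one of them meet the other along a long stretch, so that both sides are very long. In our polygon, only the long rims can be very long, and when there are two of them they are at distance $\lambda$. This gives $\kappa$.
\end{proof}

\section{An abstract gluing theorem}\label{sec:gluing}

In this section and the next, $\Ga$ is a torsion free lattice in $G$.

A {\it closed pair} consists of two bi-infinite borders $f,f'$ and an element $\ga\in\Ga$ which shifts both of them forward. Closed pairs are considered up to reindexing and up to the action of $\Ga$. If the errors are small, then $f$ and $f'$ have the same axis, that of $\ga$. An {\it $\eps$-system} is a finite nonzero measure on closed pairs such that
\begin{itemize}
\item all errors are at most $\eps$, and the normal fields of $f$ and $f'$ satisfy $|\nu+\nu'|\leq\eps$;
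\item the elements $\ga$ lie in finitely many conjugacy classes;
\item the tiles have bounded diameter, and lie in a $\Ga$-cocompact set.
\end{itemize}

Consider a kind of local pattern, such as rims, steps or gluings. Count its occurrences in one period of $f$ and of $f'$, and integrate over the system. This gives a measure on patterns modulo $\Ga$, whose $\Ga$-invariant lift we call the {\it intensity} of the pattern. Rims and seams always remember their tiles. A system is {\it balanced} if the following conditions hold.
\begin{enumerate}
\item[(B1)] There is a measure $\tau$ on tiles such that the intensity of rims is obtained by choosing a tile according to $\tau$, and counting each of its rims once.
\item[(B2)] The intensity of gluings is symmetric, that is, invariant under the exchange of the two seams.
\item[(B3)] Given a rim, the seam glued to its entry seam and the seam glued to its exit seam are conditionally independent.
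\end{enumerate}

\begin{theo}\label{theo:gluing}
For every $\delta$, there exists $\eps=\eps(n,\delta)>0$ such that if $\Ga$ admits a balanced $\eps$-system, then $\Ga$ contains a $\delta$-Fuchsian surface group, the convex hull of whose limit set lies within distance $O(1)$ of the union of the tiles of the system.
\end{theo}

Before the proof, we reduce the system to finitely many data. A {\it ribbon} $\omega$ is a loxodromic element $\ga\in\Ga$ with a $\ga$-invariant unit normal field $\nu$ along its oriented axis $A$. Its {\it circle} is $A/\langle\ga\rangle$, and its {\it opposite} $\overline\omega$ is $(\ga,-\nu)$. Its {\it lifts} are its translates under $\Ga$, indexed by $\Ga/\langle\ga\rangle$.

By Lemma \ref{lem:axis} and Ascoli's theorem, we may choose finitely many pairs of opposite ribbons, regarded as formally distinct, and assign to each closed pair one such pair $(\omega,\overline\omega)$, so that $f$ follows $\omega$ and $f'$ follows $\overline\omega$ at distance $O(\eps)$. Let $M(\omega)=M(\overline\omega)$ be the measure of the closed pairs assigned to it. Every $\Ga$-translate of $f$ or $f'$ then comes with a lift of a ribbon.

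Consider a tile $T$ and, for each of its rims, a border of the system containing that rim. The cyclic sequence of the corresponding lifted ribbons, modulo $\Ga$, is called a {\it type}. By local finiteness, there are finitely many types. The axes of the ribbons and the common perpendiculars of consecutive axes form a skew right-angled polygon, which depends only on the type, and is $O(\eps)$-close to $\partial T$. We also call its sides rims and seams. Each of its seams has a {\it class} $[\omega_1,\omega_2]$, the $\Ga$-orbit of the ordered pair of lifted ribbons preceding and following it.

\begin{lemm}\label{lem:weights}
There are nonnegative integer weights on the types, not all zero, such that
\begin{enumerate}
\item seams of class $[\omega_1,\omega_2]$ and seams of class $[\omega_2,\omega_1]$ have the same total weight;
\item the rims cover the circles of $\omega$ and of $\overline\omega$ the same number of times, for every $\omega$.
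\end{enumerate}
\end{lemm}

\begin{proof}
When (1) holds, the weighted number of rims covering a generic point of a circle is constant along that circle. So (1) and (2) form a homogeneous linear system with integer coefficients, and it suffices to find a nonzero nonnegative real solution.

For a seam $s$, let $\mathcal K(s,\cdot)$ be the conditional law of the seam glued to $s$ when $s$ is used as an exit seam. By (B1) and (B2), it is also the law of the seam glued to $s$ when $s$ is used as an entry seam. Choose a tile $T$ according to $\tau$. For its seams $s_i$, choose independently neighbours $s_i'$ with laws $\mathcal K(s_i,\cdot)$. Then, independently for each $i$, choose a border of the system, conditioned on containing the rim of $T$ from $s_i$ to $s_{i+1}$, with $s'_i$ before it and $s'_{i+1}$ after it. The resulting finite measure on types defines our real weights.

Mark a seam $s$ of $T$, with neighbour $s'$. Let $f$ be the chosen border that leaves $T$ through $s$, and $g$ the one that enters $T$ through $s$. Given $(s,s')$, the border $f$ depends on the neighbour of the preceding seam of $T$, and $g$ on the neighbour of the following one. These two seams are distinct, as a tile has at least three seams. Hence $f$ and $g$ are conditionally independent. By (B3), $f$ has the law of a border conditioned on containing the gluing $(s,s')$, and $g$ that of a border conditioned on containing $(s',s)$. By (B2), the measure on quadruples is therefore invariant under
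\begin{equation}\label{eq:flip}
(s,s',f,g)\mapsto(s',s,g,f)\;.
\end{equation}
This proves (1).

The invariance under \eqref{eq:flip} also shows that, given a border and two consecutive rims on it, the terminal point of the skew rim associated with the first one has the same law, on the axis, as the initial point of the skew rim associated with the second. So the expected lengths of the skew rims add up, over one period, to the length of the circle. Hence the circle of $\omega$ is covered $M(\omega)$ times, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gluing}]
For each type, choose a tile $T$ giving rise to it. Choose a continuous map $T\to\HH^n$ which is $O(\eps)$-close to the inclusion, and sends each side affinely onto the corresponding side of the skew polygon. Take as many copies of $T$ as prescribed by Lemma \ref{lem:weights}, and glue isometrically the seams of class $[\omega_1,\omega_2]$ to those of class $[\omega_2,\omega_1]$. These two classes are distinct since $\Ga$ is torsion free. We get a compact oriented hyperbolic surface $S_0$ with geodesic boundary, and a continuous map $S_0\to\Ga\backslash\HH^n$. Each boundary component $\partial$ covers the circle of a ribbon, with some degree $d_\partial$.

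Let $N$ be a common multiple of the numbers $4d_\partial$. Capping each $\partial$ by a disc with a cone point of order $N/d_\partial$ gives a hyperbolic orbifold. By Selberg's lemma, it has a finite manifold cover, which we may take of the same degree over all components. Replace $S_0$ by its preimage. All boundary components now have degree $N$, and by Lemma \ref{lem:weights} (2), there are as many over $\omega$ as over $\overline\omega$. Glue them in pairs, by isomorphisms of coverings of their common circle.

Let $S$ be the orientation cover of a component of the resulting closed surface, or that component itself if it is orientable. It has negative Euler characteristic. The boundary gluings are $(1+O(\eps))$-bi-Lipschitz, and we give $S$ the induced length metric. Let $F:\widetilde S\to\HH^n$ be the lifted map.

Fix a radius $R$. Since nonadjacent sides of tiles are at distance at least $\kappa$, a ball of radius $R$ in $\widetilde S$ meets a bounded number of tiles and sides. Near a common point of two adjacent tiles, their images are coplanar up to $O(\eps)$, and lie on opposite sides of their common edge. For a seam, this is because both tiles follow the same two axes, in opposite directions from the common perpendicular. For a rim, it is because they follow opposite ribbons.

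So, along any sequence of such pointed surfaces with $\eps\to0$, a subsequence converges to a complete hyperbolic surface, and the maps $F$ converge, up to isometries of $\HH^n$, to a local isometry from this surface to a totally geodesic plane. This local isometry is a covering map, hence an isometry. It follows that, as $\eps\to0$, the restriction of $F$ to every ball of radius $R$ distorts distances by $o(1)$, and has image $o(1)$-close to a totally geodesic disc. These estimates are uniform in $\Ga$ and in the system.

By the stability of broken geodesics, $F$ maps geodesics to $(1+o(1),o(1))$-quasi-geodesics. Hence $\pi_1S$ injects in $\Ga$, with $\delta$-Fuchsian image if $\eps$ is small. Every line joining two limit points stays within $O(1)$ of $F(\widetilde S)$, and the convex hull of the limit set is within $O(1)$ of the union of these lines.
\end{proof}

\section{Correcting an almost balanced system}\label{sec:corr}

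A {\it move} replaces three consecutive steps $(x_0,x_1,x_2)$ of a border by $(x_0,x_1',x_2)$. Its {\it errors} are those of the two old and the two new gluings between these steps. A $\Ga$-invariant measure on moves has {\it size} at most $\eta$ if the distributions of $(x_0,x_1,x_2)$ and of $(x_0,x'_1,x_2)$ have densities at most $\eta$ on $G^3$.

Suppose that some pairwise disjoint triples of consecutive steps are marked in the closed pairs of a system, and that their intensity dominates the distribution of $(x_0,x_1,x_2)$. Then the moves can be {\it performed}: at each marked triple, apply a move, periodically, with the probability given by the Radon--Nikodym derivative. This changes the intensities of steps, and of gluings between steps, by the integrals of the changes made by the individual moves. It changes no other gluing, and no element $\ga$.

The next result says that moves absorb any small error having two natural properties. We describe a gluing between free seams of hexagons by the pair $(x,x')$ of their frames.

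\begin{prop}\label{prop:corr}
Let $C_1$ be a constant depending only on $n$. There exists $C_2=O(1)$ such that the following holds for small $\sigma$. Let $e$ be a $\Ga$-invariant signed measure on $\{(x,x')\in G^2: d(xa,x')\leq C_1\sigma\}$, with density bounded by $\eta$ in absolute value. Assume that
\begin{enumerate}
\item both marginals of $e$ vanish;
\item $e$ is invariant under $(x,x')\mapsto(x'q,xq)$.
\end{enumerate}
Then there is a measure on moves with errors at most $C_2\sigma$, of size at most $\sigma^{-O(1)}\eta$, located within distance $O(1)$ of the support of $e$, which adds $e$ to the intensity of gluings and preserves the intensity of steps.
\end{prop}

\begin{proof}
Put $y=x'a$, and regard $e$ as a measure on the pairs $(x,y)$ with $d(x,y)\leq C_1\sigma$. Denote by $[x,y]$ the Dirac mass at $(x,y)$. A {\it square} is a quadruple $(x,\tilde x;y,\tilde y)$ of diameter $O(\sigma)$ in $G$, and its {\it boundary} is
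$$[x,y]-[\tilde x,y]+[\tilde x,\tilde y]-[x,\tilde y]\;.$$
Write $e_1\equiv e_2$ if $e_1-e_2$ is the boundary of a $\Ga$-invariant signed measure on squares, under whose total variation each of these four pairs has density at most $\sigma^{-O(1)}\eta$. We first prove that $e\equiv0$.

Let $g\in B_\sigma$. Consider the squares $(x,xg;y,w)$, where $(x,y)$ is distributed according to $e$, and $w$ is uniform in $xB_\sigma$. The terms $[xg,w]-[x,w]$ of the boundary do not involve $y$, so they integrate to zero by (1). Hence $e$ is equivalent to its right translate by $g$ in the first variable. The same holds for the second variable.

Join the identity to $aq$ by a path in $\SO(n)$, and apply this $O(1/\sigma)$ times in each variable. The supports stay within $O(\sigma)$ of the diagonal, since right translations by $\SO(n)$ are isometries. Thus $e$ is equivalent to its image under $(x,y)\mapsto(xaq,yaq)$. By (2), this image is the image $e^{T}$ of $e$ under $(x,y)\mapsto(y,x)$. Therefore $e\equiv e^T$.

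Now let $x_1,x_2$ be uniform in $xB_\sigma$, and $y_1,y_2$ uniform in $yB_\sigma$, all independent. The square $(x_1,y_1;y_2,x_2)$ has boundary
$$[x_1,y_2]-[y_1,y_2]+[y_1,x_2]-[x_1,x_2]\;.$$
Integrate against $e$. The second and fourth terms vanish by (1). The first and third are averages of small translates of $e$ and $e^T$. Hence $e+e^T\equiv0$, and so $e\equiv0$.

It remains to realise the boundary of a square by moves. Exchanging $y$ and $\tilde y$ if needed, we may assume that its weight is positive. Choose $w$ uniformly in $yacB_\sigma$, and use the two moves
$$
(xb^{-1},\tilde ya,w)\to(xb^{-1},ya,w),\qquad
(\tilde xb^{-1},ya,w)\to(\tilde xb^{-1},\tilde ya,w)\;.
$$
The changes in the middle steps cancel, as do the changes in the gluings to $w$. What remains is the boundary of the square. The bounds on errors, size and location follow from the construction.
\end{proof}

\section{Unclouding the sky by closed surfaces}\label{sec:proof}

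This section is devoted to the proof of Theorem \ref{theo:main}. We start from a homogeneous random pair of borders with perfectly balanced statistics. We divert it from the clouds, close it up, and correct the small imbalance created on the way.

Let $\sigma$ be a small parameter. The gluings that we call {\it small} below have errors bounded by a multiple of $\sigma$ which does not depend on the constants $\Lambda$ and $K$ of Step 1. Let $C_1\sigma$ be a common bound for these errors, and let $C_2\geq C_1$ be given by Proposition \ref{prop:corr}. We then choose $\Lambda$, $K$ and $E$ large, in this order and depending only on $n$. Finally, $\sigma$ is chosen small in terms of $n$ and $\delta$. No implied constant depends on $E$. Put
$$L=\lceil\sigma^{-E}\rceil,\qquad H=2\log L,\qquad D=10/\sigma\;.$$
Note that $\sigma H\to0$ as $\sigma\to0$.

Passing to a finite index subgroup, we assume that $\Ga$ is torsion free and contained in $G$. We discard the tubes of radius less than $\rho_0(D)$, which disappear after shrinking by $\rho_0(D)$. So \eqref{eq:large} holds.

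We may also assume that every parabolic fixed point $\xi$ is the centre of a horoball of $\mathcal W$. Indeed, suppose that a cloud meets a very deep horoball at $\xi$. It then overlaps its images under the generators of the translation lattice at $\xi$. So it is invariant under this lattice, and is a horoball centred at $\xi$. We can therefore add deep horoballs at the missing cusps. The set
$$Y=\{p\in\HH^n:\ \height_W(p)\leq2H\text{ for every }W\in\mathcal W\}$$
is then $\Ga$-cocompact. All our tiles will lie in $Y$.

The constructions attached to a cloud $W$ will be $P_W$-equivariant, and transported by $\Ga$ along the orbit of $W$. A $\Ga$-invariant measure on $G$ is {\it negligible} if it is a sum, over $W\in\mathcal W$, of $P_W$-invariant measures on the frames based in $Z_W$, with masses at most $\sigma^{-O(1)}L^{-2}$. As the low zones are far apart, it gives measure at most $\sigma^{-O(1)}L^{-2}$ to every unit ball.

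\stage{Step 1: The bulk.}
For $g\in G$, let $g^*=ag^{-1}a$. Let $u_k,v_k$, for $k\in\mathbb Z$, be independent random elements of $G$, whose laws are $2K$-periodic in $k$ and given as follows:
\begin{itemize}
\item $u_k$ is uniform in $B_\sigma$ for $k=-1,0,1$, and uniform in $B_{\Lambda\sigma}$ for $k=3,4,5$;
\item $v_{K+j}$ has the law of $(c^{-1}u_j^{-1}c\,u_{j+1})^*$, for $-2\leq j\leq5$;
\item for all other residues, $u_k$ and $v_k$ are the identity.
\end{itemize}
Let $y_0$ be distributed independently according to $dx/2K$, and define
$$y_{k+1}=y_k\,c\,v_k,\qquad x_k=y_ku_k\;.$$
The steps $x_k$ form a border with errors $O(\sigma)$. Its axis $A$ depends only on the sequence $(y_k)$. The steps $x'_k=R_Ax_k\zeta$ form a second border, with the same axis and the opposite normal field. We call this pair the {\it bulk}. Its distribution is invariant under $G$ and under the shift by $2K$, and we define intensities by counting over one period. A set of three consecutive indices congruent to $-1,0,1$ modulo $2K$ is a {\it slot}. The triples $(x_3,x_4,x_5)$ and their shifts by multiples of $2K$ form the {\it reserve}. We need three properties.

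\smallskip
(i) {\it Steps have intensity $2\,dx$, and gluings between steps have a symmetric intensity $Q_0$.}

Indeed, $x_{k+1}=x_k\,c\,g_k$ with $g_k=c^{-1}u_k^{-1}c\,v_ku_{k+1}$. By right invariance, $x_k$ is Haar distributed, independently of the $u$'s and $v$'s. The gluing is $(x,xag_k)$ with $x=x_kb$, and exchanging its two seams amounts to replacing $g_k$ by $g_k^*$. The sum of the laws of the $g_k$ over a period is invariant under $*$, by the choice of the $v$'s. The same argument applies to the second border, since $x_k^{-1}x'_k$ depends only on the $u$'s and $v$'s, and $x'_{k+1}=x'_k\,c\,\zeta g_k\zeta$.

\smallskip
(ii) {\it The intensity of the reserve has density at least $1$ on the triples of steps whose two errors are at most $C_2\sigma$.}

If $\Lambda$ is large, such a triple is compatible with every $y_3\in x_3B_\sigma$. So the density is at least ${\rm vol}(B_\sigma)/(2K\,{\rm vol}(B_{\Lambda\sigma})^3)$, which exceeds $1$ for small $\sigma$.

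\smallskip
(iii) {\it If $k$ belongs to a slot, then $d(R_Ay_k\zeta,\,y_km)\leq\sigma$.}

This follows, for $K$ large in terms of $\Lambda$, from Lemma \ref{lem:axis} (3) applied to the border $(y_k)$.

\stage{Step 2: Opening umbrellas.}
A hexagon is {\it high} if $\height_W>H$ at its centre, for some $W$. Let $C_0=O(1)$ bound the distance from $A$ to the centres of the hexagons of the bulk. Almost surely, the endpoints of $A$ are not points at infinity of any cloud.

Whenever $\max_A\height_W\geq H-C_0$, consider the last slot before the segment $A\cap\{\height_W\geq0\}$, and the first slot after it. Here a slot is located by projecting to $A$ the base point of its middle frame $y_k$. Cut both borders after the middle step of each of these two slots, and remove from the bulk the part between the cuts, which we call a {\it passage}. The choice of the passages depends only on $(y_k)$. They contain all high hexagons, and their ends are at height $O(1)$.

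Delete the high hexagons from the two borders of a passage. Let $s$ be a seam of a remaining hexagon which was glued to a deleted one, with frame $x$ and midpoint $p$. A plane through $p$ making an angle $\theta$ with the gradient of $\beta_p$ satisfies
\begin{equation}\label{eq:top}
\max\beta_p=\beta_p(p)+\log\frac1{\sin\theta}\;.
\end{equation}
If the plane of the frame $xa$ makes an angle less than $\sigma$ with this gradient, tilt the frame directly away from the gradient, about $p$, until the angle is $\sigma$. Lemma \ref{lem:umbrella} (a) then gives a tile $U(s)$, one of whose seams has this frame. We label $U(s)$ by $s$, and glue it to $s$. Outside a null set, $U(s)$ depends only on $s$, and the construction commutes with turning tiles over.

Each maximal run of remaining rims is prolonged, across each such seam $s$, by the adjacent long rim of $U(s)$. We call the result a {\it strand}. Each end of a strand is an end of the passage or a low seam of an umbrella. By (i), the seams $s$ occur with the same intensity as entry seams and as exit seams. So the two long rims of $U(s)$ are used equally, and the gluings between $s$ and $U(s)$ have symmetric intensity.

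A strand has $O(H)$ rims, by \eqref{eq:large} and the concavity of $\height_W$. Prolong it in both directions by exactly glued steps. By Lemma \ref{lem:axis}, the normal field of this border is within $O(\sigma H)$ of a parallel field along its axis $A'$. The maximum of $\height_W$ on $A'$ lies between $H-O(1)$ and $H+\log\frac1\sigma+O(1)$. Let $p$ be the point where it is attained.

Take the half-plane bounded by $A'$ opposite to this parallel field, and rotate it about $A'$ by at most $\sigma$, so that it makes an angle at least $\sigma$ with the gradient at $p$. Lemma \ref{lem:umbrella} (b) gives an umbrella in it. We frame this umbrella equivariantly, so that its long rim runs in the direction of the strand. The strand and this long rim form a {\it raw pair}.

We also form a raw pair from each low rim of each umbrella, of either kind. Its partner is a single new step, which starts at the same point, runs along the same line in the same direction, and has its hexagons on the opposite side.

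Every rim of every umbrella is now used exactly once. By \eqref{eq:top}, umbrellas have height at most $H+2\log\frac1\sigma+O(1)\leq 2H$, and have $O(\sigma^{-2}e^H)$ sides. Passages and seams $s$ have mass $O(e^{-(n-1)H})$, since each can be attached to a step of the bulk at height $H+O(1)$. As $n\geq3$, raw pairs have mass
\begin{equation}\label{eq:mass}
O\big(\sigma^{-2}e^{-(n-2)H}\big)=O(\sigma^{-2}L^{-2})\;.
\end{equation}

\stage{Step 3: Aligning the ends of the raw pairs.}
Prolong both borders of a raw pair by exactly glued new steps. They have the same axis, and their normal fields are opposite up to $O(\sigma H)$. Let $w_k$ and $w'_k$ be their $k$-th new steps in the forward direction. Then
$$(w_km)^{-1}w'_k=c^{-k}gc^k\;,$$
where $g$ lies in a bounded subset of $G$ and fixes the attracting point of $c$. This sequence converges exponentially fast to a bounded element $z$ of the centraliser $\RR\times\SO(n-1)$ of $c$, whose rotation part moves the inward normal direction by $O(\sigma H)$.

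The stabiliser $\RR\times\SO(n-2)$ of this direction is connected. So $z^{-1}$ is a product of $N=\lceil1/\sigma\rceil$ elements of the centraliser, each within $O(\sigma)$ of the identity, whose partial products move the normal direction by $O(\sigma H)$. Insert these elements, one at a time, in the gluings between the new steps of the second border. Stop both borders after $N+1$ new steps. Their last steps are then, up to $\sigma$, of the form $w$ and $wm$. Do the same in the backward direction.

The translation part of $z$ is bounded in terms of $K$. To make the inserted errors independent of $K$, we first shift the numbering of $(w'_k)$ by $O(1)$, so that this translation has length at most $3\lambda$, and we begin the insertions $O(1)$ steps later on both borders.

Now blur all the new steps independently. If a new step is glued to an umbrella, move it by multiplying on the right the frame of the glued seam by a uniform element of $B_\sigma$. Otherwise, do this to the frame of the step. We call the resulting pairs of finite borders {\it special pieces}.

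A low seam of an umbrella, with frame $x$, is now glued to a free seam which is uniform in $xaB_\sigma$, whether it is used as an entry or as an exit seam. So all the gluings involving umbrellas have symmetric intensity.

The new steps lie in the low zones, by concavity of $\height_W$ and the choice of $D$. By \eqref{eq:mass}, their intensity $\mu_+$ is negligible. The new gluings between steps are small. Thanks to the blurring, and to the factors $u_k$ at the ends of the passages, both $\mu_+$ and the intensity of these gluings have densities at most $\sigma^{-O(1)}L^{-2}$.

\stage{Step 4: Closing up.}
A slot is {\it good} if it does not meet a passage, and if its middle frame $y_k$ has height at most $H/2$ for all clouds. Along the bulk, select every $L$-th good slot, with a uniformly random residue modulo $L$. Cut both borders before and after the middle step of each selected slot. What is left of the bulk falls into {\it pieces}, which are pairs of finite borders. Their lengths are bounded, since outside the passages there are only $O(H)$ consecutive slots that are not good, and since there are good slots between any two passages.

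Each selected slot yields a piece made of a single pair of steps. Those with $-1\leq\height_W(y_k)\leq0$ have a $P_W$-invariant intensity, of mass comparable to $1/L$. Discard at random a fixed proportion of them, so that for each $W$, the intensity $\mu_-$ of the discarded steps has the same mass as $\mu_+$. This is possible if $E$ is large. The measure $\mu_-$ is negligible, with density at most $\sigma^{-O(1)}L^{-2}$. Finally, add the special pieces to the collection.

Every piece has an {\it initial centre} $p$ and a {\it terminal centre} $p'$ in $G$, such that
\begin{itemize}
\item its first steps are within $O(\sigma)$ of $p$ and $pm$, and its last steps are within $O(\sigma)$ of $p'c^{-1}$ and $p'c^{-1}m$, with constants independent of $\Lambda$ and $K$;
\item given $p$ and $p'$, each of these four steps has density at most $\sigma^{-O(1)}$.
\end{itemize}
For a piece of the bulk with indices from $k$ to $l$, take $p=y_k$ and $p'=y_{l+1}$, and use (iii). For a special piece, use the frames of its first border before blurring.

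The terminal and initial centres have intensities $J+\mu$ and $J+\mu'$ respectively. Here $J$ comes from the cuts which still have a piece on both sides. The measures $\mu$ and $\mu'$ are negligible. They have the same mass for each cloud, since every passage, special piece and discarded piece contributes one point to each of them. Every unit ball has measure $O(1/L)$ for $J$. The slots in the low zones that meet a passage or give a discarded piece are negligible, so
$$J(pB_\sigma)\geq\sigma^{O(1)}/L\qquad\text{for every $p$ based in a low zone.}$$

We claim that $J+\mu$ and $J+\mu'$ have a $\Ga$-invariant coupling supported on pairs at distance at most $3\sigma$. Join $\mu$ to $\mu'$ by the chains $(p_0,\dots,p_k)$ of Lemma \ref{lem:chain}. Let $J_0$ and $J_k$ be the Dirac masses at $p_0$ and $p_k$. For $0<i<k$, let $J_i$ be the normalised restriction of $J$ to $p_iB_\sigma$. The integral of $\sum_{0<i<k}J_i$ over the chains is at most $\sigma^{-O(1)}L^{-1}J$, hence at most $J$ if $E$ is large. So we may take the integral of $\sum_{0\leq i<k}J_i\otimes J_{i+1}$, and couple the rest of $J$ with itself along the diagonal. This proves the claim.

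Partition the frames based in $Y$ into cells of diameter at most $\sigma$, permuted freely by $\Ga$ with finitely many orbits. Form a directed graph having an initial and a terminal copy of each cell as vertices. The edges from initial to terminal cells are weighted by the intensity of the pieces whose centres lie in these cells. The edges from terminal to initial cells are weighted by the coupling. At each vertex, the incoming and outgoing weights agree, and the graph is finite modulo $\Ga$. So the weights on the quotient graph are a positive combination of finitely many cycles.

Run twice through each cycle, with half its weight, and lift it to a path which is periodic under some $\ga\in\Ga$. For each edge from an initial to a terminal cell in one period, choose independently a piece conditioned on its two cells. Concatenate these pieces, and extend by $\ga$. This defines a measure on closed pairs, in which the pieces occur with their given intensity. Within each piece, the two borders follow each other with inward normals opposite up to $O(\sigma H)$. So we have obtained an $O(\sigma H)$-system.

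The gluings between consecutive pieces are small. Given the centres, their two frames are independent, with densities at most $\sigma^{-O(1)}$. So their intensity has density at most $\sigma^{-O(1)}/L$. The gluings of the bulk that have been cut are also small, and satisfy the same bound. All of them lie at heights at most $H/2+O(1)$.

\stage{Step 5: Restoring the balance.}
The triples of the reserve at heights at most $H/2+O(1)$ have not been touched. By (ii), if $E$ is large, they allow us to perform there two measures on moves, with errors at most $C_2\sigma$ and of size at most $\sigma^{-O(1)}/L$.

Condition (B1) holds for the umbrellas. The rims of hexagons have the intensity given by the restriction of $2\,dx$ to the hexagons that are not high, plus the contribution of the signed measure $\mu_+-\mu_-$ on steps.

Join $\mu_+$ to $\mu_-$ by the chains of Lemma \ref{lem:chain}, and multiply each intermediate frame $p_i$ on the right by an independent uniform element of $B_\sigma$. Each $p_i$ then has density at most $\sigma^{-O(1)}L^{-2}$. For each $i<k$, perform the move
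$$(w_-,p_i,w_+)\to(w_-,p_{i+1},w_+)\;,$$
with $w_\pm$ independent and uniform in $p_ic^{\pm1}B_\sigma$. These moves have size at most $\sigma^{-O(1)}L^{-2}$, involve only small gluings, and add $\mu_--\mu_+$ to the intensity of steps. Now (B1) holds.

Next, add to the system its reverse, obtained by turning all tiles over and reading all borders backwards. Condition (B1) still holds. The gluings of rigid seams, and those involving umbrellas, have symmetric intensity. Let $Q$ be the intensity of the remaining gluings, which join two free seams of hexagons. Let $Q'$ be its image under the exchange of the two seams, and let $e=\frac12(Q'-Q)$. We check the hypotheses of Proposition \ref{prop:corr}.

By (B1), free seams occur with the same intensity as entry and as exit seams, and this is also true of those glued to umbrellas. Hence the two marginals of $Q$ are equal, and those of $e$ vanish. Since we added the reverse system, $e$ is invariant under $(x,x')\mapsto(x'q,xq)$. The restriction of $Q_0$ to the pairs of hexagons that are not high is symmetric, and so is its reverse. The measure $Q$ differs from their sum only by the small gluings that we have added or removed. Therefore $e$ is supported on small gluings at heights at most $H/2+O(1)$, and its density is bounded by $\sigma^{-O(1)}/L$.

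Perform the moves given by Proposition \ref{prop:corr}. They preserve (B1), and replace $Q$ by $\frac12(Q+Q')$. Now (B2) holds.

Condition (B3) holds by construction. A rim of a hexagon has a rigid seam at one end at least, and the seam glued to it is determined by the hexagon. A long rim of $U(s)$ is glued at one end to the seam $s$, which is its label. Every other rim of an umbrella joins two low seams, whose neighbours were blurred independently, and were not changed by the moves.

\medskip
We have constructed a balanced $O(\sigma H)$-system whose tiles lie in $Y$. If $\sigma$ is small in terms of $n$ and $\delta$, then Theorem \ref{theo:gluing} gives a $\delta$-Fuchsian surface group in $\Ga$, and $\height_W\leq2H+O(1)$ on the convex hull of its limit set, for every $W$. Theorem \ref{theo:main} follows, with
$$t=\max\{\rho_0(D),\;2D+3H\}\;.\eqno\Box$$

\section{Heights, thick parts and Dehn fillings}\label{sec:appli}

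We conclude by applying Theorem \ref{theo:main} to the clouds coming from thin parts. Write $V=\Ga\backslash\HH^n$.

\begin{proof}[Proof of Corollary \ref{coro:height}]
The maximal Margulis neighbourhood of $e$ lifts to a $\Ga$-invariant set of horoballs with disjoint interiors. A point of $V$ has height at least $t$ if and only if its lifts belong to these horoballs shrunk by $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:three}]
Fix a Margulis constant $\eps_1$ for $\HH^3$. The $\eps_1$-thin part of $V$ lifts to a set $\mathcal W$ of horoballs, and of tubes around lines, with disjoint interiors. Let $t=t(3,\frac12)$, and let $\Sigma$ be given by Theorem \ref{theo:main}.

Suppose that a nontrivial element $\ga\in\Ga$ moves a point $p$ by at most $\eps_0$. If $\eps_0$ is small in terms of $t$ and $\eps_1$, then by the pigeonhole principle in $\SO(3)$, some nontrivial power of $\ga$ moves every point of $B(p,t)$ by less than $\eps_1$. Hence $p$ lies in $W(t)$ for some $W\in\mathcal W$. This proves (1).

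Shrink the cusps of the thin part by $t+1$. Their boundary tori have no closed Euclidean geodesic shorter than $\eps_1e^{-t-1}$. By a packing argument, each of them has at most
$$N_0=\big(1+4\pi e^{t+1}/\eps_1\big)^2$$
slopes of length at most $2\pi$, and we exclude these. By the $2\pi$-theorem of Gromov and Thurston (see \cite{BlH}), any filling along slopes longer than $2\pi$ carries a complete negatively curved metric, which agrees with the metric of $V$ outside the shrunk cusps. The closed $\frac12$-neighbourhood of the convex core of $\Sigma$ is compact and locally convex, and it maps to the filled manifold by a local isometry. Such a map into a nonpositively curved space is $\pi_1$-injective \cite[Prop.~II.4.14]{BH}. This proves (2).
\end{proof}

\end{document}
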